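# A Bishop–Gromov inequality with the optimal exponent for graphs of non-negative Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ have maximum degree $\Delta$ and non-negative Ollivier (equivalently, Lin–Lu–Yau) curvature, and let $M(r)$ be the largest volume of a ball of radius $r$. We prove that $M(R)/M(r)\le C_\Delta(R/r)^{\lfloor\Delta/2\rfloor}$ for $1\le r\le R$. In particular, up to a constant, $G$ grows no faster than the lattice $\mathbb Z^{\lfloor\Delta/2\rfloor}$. This gives diameter and spectral gap bounds of optimal order, and recurrence for $\Delta\le5$. The theorem extends to uniformly elliptic edge weights. In that class, we show that volume doubling about a fixed centre and diffusivity of the random walk can both fail.

## 1. Introduction

Steinerberger [18] tests a notion of graph curvature by the comparison theorems it satisfies, and uses the curvatures of Ollivier [15] and Lin–Lu–Yau [12] as benchmarks. Volume comparison is missing from his list. It is false for his own curvature, which is positive on every finite transitive graph, expanders included. For Ollivier curvature, the existence of a Bishop–Gromov theorem is Problem L of [16]. We prove one with the optimal exponent.

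**Setting.** Let $G$ be a connected graph with vertex set $\mathcal V$, graph distance $d$, and degrees at most $\Delta\ge2$. Fix $p>0$ and let
$$Lf(x)=\sum_{y\sim x}q(x,y)(f(y)-f(x)),\qquad q(x,y)\ge p,\qquad\sum_{y\sim x}q(x,y)\le1 .$$
We assume that $c_{xy}=m(x)q(x,y)$ is symmetric for a measure $m$ with $p\le m\le1$. We assume *non-negative Ollivier curvature*: the kernel $I+L/2$ does not increase the Wasserstein distance $W_1$.

For simple random walk, take $q=1/\deg$, $m=\deg/\Delta$ and $p=1/\Delta$. The assumption is then equivalent to non-negative Lin–Lu–Yau curvature. Put
$$V(x,r)=m(B(x,r)),\qquad M(r)=\sup_xV(x,r),\qquad k=\lfloor\Delta/2\rfloor .$$

**Previous results.** The following are known for simple random walk.

- Salez [17] proved that these graphs cannot be expanders; see also [14].
- Zhou [19] proved $\log M(r)\le\exp(C\sqrt{\log r\log\log r})$.
- Brena, Hutchcroft and Münch [2] proved $|B(x,r)|\le r^{C\Delta^3}$ for transitive graphs. They conjectured polynomial growth and diffusivity in general.
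- Polynomial growth in general is the result of the December 2026 preprints [3, 4]. I have not been able to consult their full texts, and nothing below depends on them.

Graphs of degree at most $3$ are studied in [7]. For Bakry–Émery curvature, a different condition, volume doubling is proved in [8].

**New results.** To my knowledge, the optimal exponent, the relative inequality, and the counterexample below are new.

**Theorem 1.** There is $C=C(\Delta,p)$ such that
$$\frac{M(R)}{M(r)}\le C\Big(\frac Rr\Big)^{\lfloor\Delta/2\rfloor}\qquad(1\le r\le R).$$
In particular, $|B(x,R)|\le CR^{\lfloor\Delta/2\rfloor}$ for every vertex $x$ and every $R\ge1$.

**Corollary 2.**

1. If $G$ is vertex-transitive, then $|B(x,R)|\le C(R/r)^k|B(x,r)|$ for $1\le r\le R$.
2. If $G$ has $n<\infty$ vertices, its diameter is at least $cn^{1/k}$ and its spectral gap is at most $Cn^{-2/k}$.
3. If $\Delta\le5$, the walk is recurrent.

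The graphs $\mathbb Z^k$, $(\mathbb Z/N\mathbb Z)^k$ and $\mathbb Z^3$ show that the exponents and the number $5$ are optimal. In the generality of Theorem 1, the supremum over centres cannot be removed.

**Theorem 3.** There is a subgraph of the square lattice, with conductances bounded above and below and non-negative Ollivier curvature, and a vertex $o$, such that
$$\sup_r\frac{V(o,2r)}{V(o,r)}=\infty,\qquad\sup_t\frac{\mathbb E_o\,d(o,X_t)}{\sqrt t}=\infty .$$

So the weighted analogue of the diffusivity conjecture of [2] is false. We do not settle that conjecture, or doubling about a fixed centre, for unweighted graphs.

**Method.** We build almost harmonic maps $\Phi:\mathcal V\to\mathbb R^j$. Curvature forces every linear combination of the coordinates to almost attain its local Lipschitz constant at most vertices (§4). The increments of $\Phi$ at such a vertex then span an almost symmetric polytope, so $2j\le\Delta$ (§5). If $\Phi$ fails to separate points, we construct paths in its fibres and obtain one more coordinate (§6). The process therefore ends with a coarsely bi-Lipschitz map into $\mathbb R^j$, with $j\le k$, on a definite fraction of a ball (§7).

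This outline is inspired by the splitting maps of [6, 11]. Harmonic functions with extremal gradient appear in [9, 10].

Unless indicated otherwise, constants $c,C$ depend only on $\Delta$ and $p$.

## 2. Coupling estimates

Let $X_t$ be the continuous-time walk, $P_t=e^{tL}$ its semigroup, and $p_t(x,y)$ its transition probabilities. Write
$$|\nabla f|(x)=\max_{y\sim x}|f(y)-f(x)|,\qquad\partial f(x)=\max_{y\sim x}(f(y)-f(x)),\qquad D_t(x)=\mathbb E_xd(x,X_t).$$

Optimal couplings of $I+L/2$ give a Markov coupling $(X_t,Y_t)$ of two walks that stay together after meeting. Its generator $\mathcal L$ has total rate at most $2$. The distance $Z=d(X,Y)$ has jumps of size at most $2$ and satisfies $\mathcal LZ\le0$.

For $x\ne y$, fix a neighbour $x'$ of $x$ closer to $y$. Split each joint jump $(x,y)\to(x',b)$ into two jumps of the same rate, to $(x',y)$ and to $(x,b)$. This does not increase $\mathcal LZ$, because $d(x,b)\le1+d(x',b)$. So we may assume that *while $Z>0$, the walk $X$ jumps alone towards $Y$ at rate at least $p$*. We call this the solo jump. Note also that $\mathcal LZ^2\le8\cdot1_{Z>0}$.

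In the next lemma, (a) and the case $w=1$ of (b) are standard [2, 13, 14]. Part (d) uses coupling by change of measure, as in [1].

**Lemma 2.1.** Start the coupling at $(x,y)$ and let $\rho=d(x,y)$.

(a) If $f$ is $1$-Lipschitz, so is $P_tf$. Moreover $\operatorname{Var}f(X_t)\le t$, and $\mathbb P(f(X_t)>P_tf(x)+u)\le e^{-u^2/4t}$ for $0\le u\le2t$.

(b) There is $c_0\in(0,1]$ such that, if $r\ge1$, $t\le r^2$ and $\operatorname{Lip}(\log w)\le c_0/r$, then
$$\mathbb E[1_{Z_t>0}\,w(X_t)]\le C\rho\,t^{-1/2}P_tw(x).$$

(c) $\mathbb EZ_t^2\le\rho^2+\min(8t,C\rho\sqrt t)$. For $g\ge0$,
$$\mathbb E[Z_tg(X_t)]\le\rho\,\big(P_tg(x)+C\sqrt t\operatorname{Lip}g\big).$$

(d) If $P_t1_S(y)\ge a>0$, then $P_t1_S(x)\ge\frac{a^2}4\exp\big(-\frac{4\rho^2}{pa^2t}\big)$.

(e) If $|\nabla f|\le g$, then $|\nabla f|\le P_tg+C(1+\sqrt t)\operatorname{Lip}g+t\operatorname{Lip}(Lf)$.

*Proof.* (a) The first claim follows from $\mathbb EZ_t\le\rho$. Hence the martingale $P_{t-s}f(X_s)$ has jumps of size at most $1$, at rate at most $1$. Its variance is at most $t$, and its centred exponential moment of order $\lambda\in[0,1]$ is at most $e^{\lambda^2t}$.

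(b) The case $t\le1$ is trivial. Otherwise put $\sigma=\sqrt t$, $\kappa=c_0/\sigma$, $\omega(z)=1-e^{-z/\sigma}$ and
$$H_s=\exp\big((P_{t-s}\log w)(X_s)-\kappa^2s\big).$$
By (a), $H$ is a supermartingale with jumps of size at most $2\kappa H$. Concavity and the solo jump give $\mathcal L\omega(Z)\le-\frac p{2\sigma^2}e^{-Z/\sigma}1_{Z>0}$. The covariation rate of $\omega(Z)$ and $H$ is at most $C\kappa\sigma^{-1}e^{-Z/\sigma}1_{Z>0}H$. So, for small $c_0$,
$$\omega(Z_s)H_s+\frac p{4\sigma^2}\int_0^se^{-Z_u/\sigma}1_{Z_u>0}H_u\,du$$
is a supermartingale, with initial value at most $\rho H_0/\sigma$. Since $1_{Z>0}=\omega(Z)+e^{-Z/\sigma}1_{Z>0}$,
$$t\,\mathbb E[1_{Z_t>0}H_t]\le\int_0^t\mathbb E[1_{Z_s>0}H_s]\,ds\le C\sigma\rho H_0 .$$
Finally, $H_0\le P_tw(x)$ by Jensen's inequality.

(c) By (b), $\int_0^t\mathbb P(Z_s>0)\,ds\le C\rho\sqrt t$. The processes $Z_s^2$ and $Z_sP_{t-s}g(X_s)$ have drifts at most $8\cdot1_{Z>0}$ and $4\operatorname{Lip}(g)1_{Z>0}$, respectively.

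(d) Let $\mathbb Q$ be the law obtained by speeding up a solo clock of rate $p$ by the factor $1+\theta$, where $\theta=2\rho/(pat)$. The law of $Y$ is unchanged, and $Z$ has drift at most $-p\theta$ until it vanishes. Thus $\mathbb Q(Z_t>0)\le a/2$ and $\mathbb Q(X_t\in S)\ge a/2$. Now use Cauchy–Schwarz and $\mathbb E(d\mathbb Q/d\mathbb P)^2\le e^{p\theta^2t}$.

(e) For $y\sim x$, Dynkin's formula gives
$$|f(y)-f(x)|\le\mathbb E\big[Z_t(g(X_t)+Z_t\operatorname{Lip}g)\big]+t\operatorname{Lip}(Lf).$$
Apply (c). ∎

By (a), $\mathbb E_xd(o,X_t)\le d(o,x)+D_t(o)$. Hence $D_t(x)$ is $2$-Lipschitz in $x$ and subadditive in $t$. Also $D_t\le t$. Since $m(S)=\sum_xm(x)P_t1_S(x)$, part (d) gives
$$P_t1_S(y)\ge a,\quad d(x,y)\le\Lambda r,\quad t\ge r^2/\Lambda\quad\Longrightarrow\quad m(S)\ge c(a,\Lambda)V(x,r).\tag{1}$$

## 3. Diffusive points

In view of Theorem 3, we must keep track of where the walk is diffusive. Define
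$$\alpha(x,r)=\sup_{0<t\le r^2}\frac{D_t(x)}{r^{1/2}t^{1/4}}\le r .$$
Subadditivity gives
$$D_t(x)\le\alpha(x,r)\,r\big[(t/r^2)^{1/4}+t/r^2\big]\qquad(t>0).\tag{2}$$
So changing $r$ by a bounded factor changes $\alpha$ by a bounded factor.

**Lemma 3.1.** If $r\ge1$, $\operatorname{Lip}(\log w)\le c_0/r$ and $W=\sum mw<\infty$, then $\sum_xm(x)w(x)\alpha(x,r)\le CW$.

*Proof.* Let $\dot p$ denote the time derivative. Reversibility and summation by parts give
$$m(x)\dot p_{2t}(x,z)=-\sum_{\text{edges }ab}c_{ab}\,\big(p_t(a,x)-p_t(b,x)\big)\big(p_t(a,z)-p_t(b,z)\big).$$
Take absolute values. Apply Lemma 2.1(b) with weight $w$ to the sum over $x$, and with weight $1$ to the sum over $z$. For $t\le r^2$ this gives
$$\sum_xm(x)w(x)\|\dot p_{2t}(x,\cdot)\|_1\le\frac Ct\sum_{ab}c_{ab}\big(P_tw(a)+P_tw(b)\big)\le\frac{CW}t .$$
So for $T\le r^2$, the quantity $\ell_T(x)=\int_{T/2}^T\|\dot p_s(x,\cdot)\|_1ds$ has mean at most $C$ under $mw/W$.

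Suppose $s,s'\le T$ and $\|p_s(x,\cdot)-p_{s'}(x,\cdot)\|_1\le1$. Chebyshev's inequality, applied to $d(x,\cdot)$ under both laws, gives $|D_s(x)-D_{s'}(x)|\le6\sqrt T$. Therefore $D_T^*=\sup_{s\le T}D_s$ satisfies
$$D_T^*\le D^*_{T/2}+6\sqrt T(1+\ell_T).$$
Summing over dyadic times shows that $D_T^*$ has mean at most $C\sqrt T$. To finish, use $\alpha(x,r)\le r^{-1}\sum_{i\ge0}2^{(i+1)/4}D^*_{2^{-i}r^2}(x)$. ∎

**Lemma 3.2.** Suppose $r,A\ge1$ and $\alpha(o,r)\le A$.

(i) $V(o,\lambda r)\le e^{C_A\lambda}V(o,r)$ for all $\lambda\ge1$.

(ii) Given $\Lambda,\varepsilon>0$, there is $A'=A'(A,\Lambda,\varepsilon)$ such that, whenever $d(o,x)\le\Lambda r$ and $r^2/\Lambda\le t\le\Lambda r^2$,
$$\mathbb P_x\big(d(o,X_t)\le A'r,\ \alpha(X_t,r)\le A'\big)\ge1-\varepsilon .$$

*Proof.* (i) Take $t=(4A)^{-4}r^2$, so that $D_t(o)\le r/4$. Let $i\ge1$. By Chebyshev's inequality, $P_t1_{B(o,ir)}\ge1/2$ on $B(o,(i-1)r)$. By Lemma 2.1(d), it is at least $c_A$ on $B(o,(i+1)r)$. Summing against $m$ gives $V(o,ir)\ge c_AV(o,(i+1)r)$.

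(ii) By (2), there is $\Lambda'$ such that $X_t\in B(o,\Lambda'r)$ with probability at least $1-\varepsilon/2$. Apply Lemma 3.1 to $w=e^{-2C_Ad(o,\cdot)/r}$ at scale $c_0r/(2C_A)$. If this scale is below $1$, use $\alpha\le r$ instead. Together with (i), this shows that
$$S=\{v\in B(o,\Lambda'r):\alpha(v,r)>A'\}$$
has measure at most $C(A,\Lambda')V(o,r)/A'$. By (1), $P_t1_S(x)\le\varepsilon/2$ when $A'$ is large. ∎

## 4. One steep edge forces steepness almost everywhere

This section concerns a sequence of chains with the same $\Delta,p$. We suppress the index. Suppose we are given $r\to\infty$, $\delta\to0$, vertices $x$, and functions $f$ and $g\ge0$. With $T=r^2$, assume
$$\begin{gathered}|\nabla f|\le1+g,\qquad\operatorname{Lip}g\le\delta/r,\qquad P_Tg(x)\le\delta,\qquad\operatorname{Lip}(Lf)\le\delta/r^2,\\|\nabla f|\ge1-\delta\ \text{ at some vertex within distance }O(r)\text{ of }x.\end{gathered}\tag{S}$$

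Define the *defect* $e(a,b)=d(a,b)-f(b)+f(a)$. It satisfies the triangle inequality and is additive along geodesics. Put $g_s=P_{T-s}g$. Lemma 2.1(e) gives $|\nabla f|\le1+g_s+C\delta$ for $0\le s\le T$. Hence, with $\rho=d(a,b)$,
$$e(a,b)\ge-\rho\,\big(g_s(a)+C\delta+\delta\rho/r\big).\tag{3}$$

Run the coupling from $(a,b)$ for a time $u\le T-s$. The mean of $f(Y)-f(X)$ changes by at most $\delta\rho$. So
$$\mathbb Ee(X_u,Y_u)+(\rho-\mathbb EZ_u)\le e(a,b)+\delta\rho .$$
We bound the negative part of $e(X_u,Y_u)$ using (3) at time $s+u$ and Lemma 2.1(c). With
$$\Upsilon=e(a,b)+C\rho\,\big(g_s(a)+\delta+\delta\rho/r\big),$$
we obtain
$$\mathbb E|e(X_u,Y_u)|+(\rho-\mathbb EZ_u)\le\Upsilon,\qquad\mathbb E(Z_u-\rho)^2\le8u+2\rho\Upsilon .\tag{4}$$

**Proposition 4.1.** Assume (S). Fix $\varepsilon,\theta\in(0,1]$ and $\Lambda>0$.

(a) With $\mathbb P_x$-probability tending to $1$, there is $y$ with $d(X_{\theta T},y)=\lceil\Lambda r\rceil$ and $e(X_{\theta T},y)\le\varepsilon r$.

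(b) $T^{-1}\int_0^T\mathbb P_x\big(\partial f(X_s)\le1-\varepsilon\big)\,ds\to0$.

*Proof of (a).* Replacing $r$ by $\sqrt\theta\,r$ and $g$ by $g_{\theta T}+C\delta$ reduces the claim to $\theta=1$. Let $\mathcal B$ be the set of vertices that have no such $y$. Suppose that $P_T1_{\mathcal B}(x)\ge\beta>0$ along a subsequence. Constants in this proof may depend on $\beta$ and on the $O(r)$ in (S).

*Step 1: a macroscopic steep pair.* Let $U=\{P_{T/2}1_{\mathcal B}\ge\beta/2\}$. Then $\mathbb P_x(X_{T/2}\in U)\ge\beta/2$. The variance bound therefore gives $\mathbb E_xd(X_{T/2},U)\le Cr$.

Run the coupling for time $T/2$ from the steep edge in (S), oriented so that $f$ increases. By (4) and Lemma 2.1,
$$\mathbb EZ\to1,\qquad\mathbb E|e(X,Y)|\to0,\qquad\mathbb E[Zg_{T/2}(X)]\to0,$$
$$\mathbb P(Z>0)\le C/r,\qquad\mathbb EZ^2\le Cr,\qquad\mathbb E[Z\,d(X,U)]\le Cr .$$
Under the size-biased law $Z\,d\mathbb P/\mathbb EZ$, the event $Z\le cr$ has small probability when $c$ is small. Markov's inequality under this law now yields a pair $(a,b)$ with
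$$\rho_0:=d(a,b)\in[cr,Cr],\quad d(a,U)\le Cr,\quad g_{T/2}(a)\le\delta_0,\quad e(a,b)\le\delta_0r,$$
where $\delta\le\delta_0\to0$. By Lemma 2.1(d),
$$P_{T/2}1_{\mathcal B}(a)\ge c.\tag{5}$$

*Step 2: lengthening the pair.* Fix a large integer $J$. Put $\sigma=r/\sqrt{2J}$, $s_i=T/2+i\sigma^2$ and $\delta_{i+1}=\sqrt{\delta_i}$. We construct pairs $(a_i,b_i)$ for $0\le i\le J$, starting at $(a,b)$. The points $a_i$ will be the walk from $a$, sampled at times $i\sigma^2$. Write $\rho_i=d(a_i,b_i)$. We stop constructing the $b_i$ as soon as one of the following fails:
$$10\sigma\le\rho_i\le Jr,\qquad e(a_i,b_i)\le\delta_ir,\qquad g_{s_i}(a_i)\le\delta_i.\tag{6}$$

Let $S_i$ be the set of vertices $v$ having a partner $v'$ with $3\sigma\le d(v,v')\le17\sigma$ and $e(v,v')\le\delta_{i+1}r/2$. Run the coupling from $(a_i,b_i)$ for time $\sigma^2$, reaching $(a_{i+1},v)$. If $v\in S_i$, let $b_{i+1}$ be a partner of $v$. Otherwise let $b_{i+1}=v$.

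We claim that the first case has probability bounded below. Take $b^-$ on a geodesic from $a_i$ to $b_i$ with $d(b^-,b_i)=\lfloor10\sigma\rfloor$. By (3) and (6), both $(a_i,b_i)$ and $(b^-,b_i)$ have $\Upsilon\le C_J\delta_ir$. So (4) gives $P_{\sigma^2}1_{S_i}(b^-)\ge1/2$ eventually. By Lemma 2.1(d), $P_{\sigma^2}1_{S_i}(b_i)\ge c_1$, where $c_1>0$ does not depend on $J$.

By (4) and Markov's inequality, the last two conditions in (6) hold at step $i+1$ with conditional probability $1-o(1)$. Moreover,
$$\rho_{i+1}-d(a_{i+1},v)=e(a_{i+1},b_{i+1})-e(a_{i+1},v)+f(b_{i+1})-f(v).$$
This quantity vanishes if $v\notin S_i$, and its absolute value is always at most $17\sigma$. By (3) and (4), it is at least $2\sigma$ on $\{v\in S_i\}$, outside an event of probability $o(1)$. Using (4) again, the increments before stopping eventually satisfy
$$c_1\sigma\le\mathbb E[\rho_{i+1}-\rho_i\mid\text{past}]\le17\sigma,\qquad\operatorname{Var}(\rho_{i+1}\mid\text{past})\le C\sigma^2 .$$

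Consider the martingale part of the stopped sequence $(\rho_i)$. By the Hájek–Rényi maximal inequality, its absolute value is at most $(\rho_0+c_1i\sigma)/2$ for all $i$, except with probability at most
$$\sum_{i\ge1}\frac{C\sigma^2}{(\rho_0+c_1i\sigma)^2}\le\frac C{\sqrt J}.$$
For large $J$, this bound on the martingale part prevents the first condition in (6) from failing.

So with probability at least $1-C/\sqrt J-o(1)$, condition (6) holds at step $J$ and $\rho_J\ge c_1J\sigma/2\ge\Lambda r+1$. Take the vertex at distance $\lceil\Lambda r\rceil$ from $a_J$ on a geodesic to $b_J$. By (3) and additivity, it witnesses $a_J\notin\mathcal B$. For large $J$ this contradicts (5).

*Proof of (b).* By (a), with probability $1-o(1)$, the vertex $a=X_{\theta T}$ has $g_{\theta T}(a)=o(1)$ and has a partner at distance $\lceil\Lambda r\rceil$ with defect $o(r)$. Run the coupling from this pair until time $T$. It has $\Upsilon=o(r)$.

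The function $\psi(z)=z+r-\sqrt{r^2+z^2}$ is increasing, concave and $2$-Lipschitz. It satisfies $\psi(0)=0$, and $\psi''\le-c/r$ on $[-2r,2r]$. Let $\mathcal A_s$ be the event that $\partial f(X_s)\le1-\varepsilon$, $Z_s>0$ and $|e(X_s,Y_s)|\le r$. On $\mathcal A_s$, the solo jump lowers $e$ by at least $\varepsilon$. Therefore
$$\mathcal L\psi(e)\le2\delta Z/r^2-(c\varepsilon^2/r)1_{\mathcal A_s}.$$
Integrating and using (4) gives $\int\mathbb P(\mathcal A_s)\,ds=o(T)$. Also by (4),
$$\mathbb P\big(Z_s=0\text{ or }|e(X_s,Y_s)|>r\big)\le8/\Lambda^2+o(1).$$
So the upper limit in (b) is at most $\theta+8/\Lambda^2$. Let $\theta\to0$ and $\Lambda\to\infty$. ∎

## 5. Good vertices

Give $\mathbb R^j$ its Euclidean norm. Call $\Phi:\mathcal V\to\mathbb R^j$ *$R$-smooth* if
$$\operatorname{Lip}\Phi\le1,\qquad|L\Phi|\le1/R,\qquad\operatorname{Lip}(L\Phi)\le1/R^2 .$$
Write $\Phi_\xi=\xi\cdot\Phi$. A vertex $x$ is *$(\eta,\delta,r)$-good for $\Phi$* if $\Phi$ is $(r/\delta)$-smooth and, for every unit vector $\xi$ and every vertex $v$,
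$$\partial\Phi_\xi(x)\ge\eta,\qquad|\nabla\Phi_\xi|(v)\le\partial\Phi_\xi(x)+\delta\Big(1+\frac{d(x,v)}r\Big).\tag{7}$$
We always take $\eta,\delta\in(0,1]$. Goodness persists when $r$ decreases. For $j=0$, every vertex is good.

**Lemma 5.1.** For each $\eta$ there is $\delta$ such that no map into $\mathbb R^{k+1}$ has an $(\eta,\delta,r)$-good vertex, for any $r$.

*Proof.* The function $\xi\mapsto\partial\Phi_\xi(x)$ is the support function of
$$\operatorname{conv}\{\Phi(y)-\Phi(x):y\sim x\}.$$
Along a sequence of good vertices with $\delta\to0$, these polytopes subconverge to a polytope $\Pi$. It has at most $\Delta$ vertices and contains the ball of radius $\eta$. Taking $v=x$ in (7) shows that $\Pi=-\Pi$. But a symmetric polytope of dimension $k+1$ has at least $2k+2>\Delta$ vertices. ∎

The next result turns independence of gradients near one point into goodness on a large set.

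**Proposition 5.2.** For all $\eta,\delta$ there is $\theta>0$ with the following property. Let $1\le j\le k+1$, let $R\ge1/\theta$, and let $\Phi:\mathcal V\to\mathbb R^j$ be $R$-smooth. Suppose that, for each unit $\xi$, we have $|\nabla\Phi_\xi|\ge2\eta$ somewhere in $B(z,\theta R)$. Then for some $s\in[\theta^2R^2,R^2]$,
$$\mathbb P_z\big(X_s\text{ is }(\eta,\delta,\theta R)\text{-good}\big)\ge1/2 .$$

*Proof.* Suppose there are counterexamples with $\theta\to0$. Put $r_i=\theta^{1/2}\varepsilon^{-2i}R$ for $0\le i\le J$, where $\varepsilon\to0$ and $J\to\infty$ so slowly that $r_J\le\varepsilon R$. For unit $\xi$, define
$$h_i^\xi(v)=\sup_a\big(|\nabla\Phi_\xi|(a)-\varepsilon\,d(v,a)/r_i\big),\qquad N_i(\xi)=P_{r_i^2}h_i^\xi(z).$$
Both take values in $[0,1]$ and are $1$-Lipschitz in $\xi$. The function $h_i^\xi$ is the least $(\varepsilon/r_i)$-Lipschitz majorant of $|\nabla\Phi_\xi|$. So Lemma 2.1(a) and (e) give
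$$h_i^\xi\le P_uh_i^\xi+C\varepsilon\qquad(u\le r_i^2).\tag{8}$$
Hence $N_i\ge2\eta-C\varepsilon$. Since $h_i^\xi\le h^\xi_{i+1}$, we also get $N_i\le N_{i+1}+C\varepsilon$.

For some $i<J$, the average of $N_{i+1}-N_i$ over the unit sphere is at most $1/J$. The lower bound $-C\varepsilon$ and the Lipschitz property then force $\sup|N_{i+1}-N_i|\to0$.

Fix $\xi$. Write $N=N_{i+1}(\xi)$, $h=h^\xi_{i+1}$ and $T=r_{i+1}^2-r_i^2$. We claim that, with probability $1-o(1)$, (S) holds for
$$x=X_{r_i^2},\qquad f=\Phi_\xi/N,\qquad g=(h/N-1)^+,$$
with some error parameter tending to $0$. The pointwise and Lipschitz bounds are immediate. By the variance bound, $\mathbb E\,P_Tg(x)\le\varepsilon/N$, and $h_i^\xi(x)=N+o(1)$ in probability. The latter gives a vertex within distance $r_i/\varepsilon\le\sqrt T$ of $x$ where $|\nabla f|\ge1-o(1)$. This proves the claim.

Let $s$ be uniform on $[r_i^2,r_{i+1}^2]$. By Proposition 4.1(b), $\partial\Phi_\xi(X_s)\ge N-o(1)$ with probability $1-o(1)$. By (8),
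$$h(X_s)\le P_{r_{i+1}^2-s}h(X_s)+C\varepsilon,$$
and the first term on the right has mean $N$ and variance at most $\varepsilon^2$. So, with probability $1-o(1)$,
$$|\nabla\Phi_\xi|(v)\le N+o(1)+\varepsilon\,d(X_s,v)/r_{i+1}\quad\text{for all }v .$$

Apply this to each $\xi$ in a fixed, sufficiently fine net of the sphere. Then $X_s$ is $(\eta,\delta,r_{i+1})$-good with probability $1-o(1)$. The same holds for some deterministic $s$, a contradiction. ∎

## 6. A map that fails to separate points can be extended

**Proposition 6.1.** For each $\eta$ there is $\eta'\in(0,\eta]$ such that, for all $A\ge1$ and $\delta'$, there is $\delta$ with the following property.

Let $0\le j\le k$ and $r\ge1/\delta$. Let $x_0$ be $(\eta,\delta,r)$-good for $\Phi:\mathcal V\to\mathbb R^j$. Suppose $x,y\in B(x_0,Ar)$ satisfy $\alpha(x,r),\alpha(y,r)\le A$ and
$$d(x,y)>\frac8\eta|\Phi(x)-\Phi(y)|+\frac r2 .$$
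Then there is $\Phi':\mathcal V\to\mathbb R^{j+1}$ whose $(\eta',\delta',\delta r)$-good vertices in $B(x,r/\delta)$ have measure at least $\delta V(x,r)$.

*Proof.* We take $\eta'=c\eta$, with $c=c(\Delta,p)$ determined in Step 4. Suppose there are counterexamples, indexed by $n$, with $\delta_n\to0$. Pass to a subsequence on which $j$ is constant and the polytopes at $x_0$ converge to $\Pi=-\Pi$, as in Lemma 5.1. Let $\|\cdot\|$ be the norm with unit ball $\Pi$.

*Step 1: the limit space.* Fix a non-principal ultrafilter. Let $\mathbb X$ be the ultralimit of $(\mathcal V_n,d/r_n,x_n)$. It is a complete geodesic space [5, Chapter I.5]. By (7), the maps $(\Phi_n-\Phi_n(x_n))/r_n$ converge to a $1$-Lipschitz map $\Phi:\mathbb X\to(\mathbb R^j,\|\cdot\|)$.

For $v=(v_n)\in\mathbb X$, put $D_t(v)=\lim D_{tr_n^2}(v_n)/r_n$, and let
$$\mathbb Y=\{v\in\mathbb X:D_t(v)\to0\text{ as }t\to0\}.$$
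Each $D_t$ is $2$-Lipschitz, so $\mathbb Y$ is closed and therefore complete. It contains $x$ and $y$. Their distance $\ell$ satisfies
$$1/2\le\ell\le2A,\qquad|\Phi(x)-\Phi(y)|\le\eta\ell/8 .$$

We use the following *selection principle*. Start finitely many walks at representatives of points of $\mathbb X$, couple them arbitrarily, and run them for time $tr_n^2$, with $t>0$ fixed. Suppose that events $\mathcal A_n$ have positive limiting probability. Then we can select outcomes in $\mathcal A_n$ whose endpoints define points of $\mathbb Y$. Indeed, by Lemma 3.2(ii), for a large fixed $A'$ we may also require each endpoint to lie in $B(x_n,A'r_n)$ and to satisfy $\alpha(\cdot,r_n)\le A'$.

*Step 2: moving segments.* Suppose $j\ge1$, and let $\zeta$ be a vertex of $\Pi$. A *$\zeta$-segment of length $s\ge0$* is a pair $(a,b)$ with
$$d(a,b)=s,\qquad\Phi(b)-\Phi(a)=s\zeta .$$
Choose $\xi$ whose maximum on $\Pi$ is $1$ and is attained only at $\zeta$. Put $f=\Phi_\xi$. Then $(a,b)$ is a $\zeta$-segment exactly when $f(b)-f(a)=d(a,b)$.

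By (7) and $\alpha(x_n,r_n)\le A$, the functions $f_n=\xi\cdot\Phi_n$ satisfy (S) from any starting vertices at distance $O(r_n)$ from $x_n$. This has two consequences.

- Run the coupling from a $\zeta$-segment of length $s$ for rescaled time $t\le1$. By (4), the defect is $o(r_n)$ with probability $1-o(1)$. So selected outcomes can be taken to be $\zeta$-segments. The rescaled length has limiting mean square deviation at most $8t$ from $s$.
- Each $b\in\mathbb Y$ starts a $\zeta$-segment in $\mathbb X$ of any given length $s$. Indeed, Proposition 4.1(a) and $D_\theta(b)\to0$ show that $r_n^{-1}\big(\max_{B(b_n,sr_n)}f_n-f_n(b_n)\big)$ has limit $s$. Take maximizers.

**Claim.** Let $(a,b)$ be a $\zeta$-segment in $\mathbb Y$ of length $s$. Let $a'\in\mathbb Y$ and $s'\ge0$. Then there is a $\zeta$-segment $(a',b')$ in $\mathbb Y$ of length $s'$ with
$$d(b,b')\le K\big(d(a,a')+|s-s'|\big),\qquad K=K(p).$$

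Fix $\varepsilon>0$ and put $\rho=d(a,a')$. If $\rho>0$, run the coupling from $(a,b)$ for a small rescaled time $t$. By Lemma 2.1(d), the first walk ends within $\varepsilon$ of $a'$ with limiting probability at least $\frac1{16}e^{-16\rho^2/(pt)}$. By Lemma 2.1(a), the second walk ends farther than $D_t(b)+K_0\rho$ from $b$ with limiting probability at most $e^{-K_0^2\rho^2/(4t)}$.

Take $K_0=9/\sqrt p$. For small $t$, the first bound exceeds the second. Selection gives a $\zeta$-segment $(a_1,b_1)$ in $\mathbb Y$ with
$$d(a_1,a')\le\varepsilon,\qquad d(b_1,b)\le K_0\rho+\varepsilon .$$
Its length $s_1$ satisfies $|s_1-s|\le(K_0+1)\rho+2\varepsilon$. If $\rho=0$, simply take $(a_1,b_1)=(a,b)$.

Next, shorten this segment along a geodesic, or extend it from $b_1$. This gives a $\zeta$-segment $(a_1,\tilde b)$ in $\mathbb X$ of length $s'$, with $d(b_1,\tilde b)=|s_1-s'|$. Run the coupling from it for a very short time. Since $a_1,b_1\in\mathbb Y$, Lemma 2.1(a) and selection give a $\zeta$-segment $(a_2,b_2)$ in $\mathbb Y$, of some length $s_2$, with
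$$d(a_2,a_1)\le\varepsilon,\qquad|s_2-s'|\le\varepsilon,\qquad d(b_2,b_1)\le|s_1-s'|+\varepsilon .$$

This proves the claim up to errors $O(\varepsilon)$. Repeat the construction with $\varepsilon=2^{-i}(\rho+|s-s'|)$ for $i=1,2,\dots$. The resulting segments form a Cauchy sequence, and its limit proves the claim.

The claim extends to signed lengths, where length $-s$ means a $(-\zeta)$-segment of length $s$. To change sign, pass through length $0$.

*Step 3: an almost vertical chain.* Fix a small $\mu>0$. We first find a chain $x=z_0,\dots,z_I=y$ in $\mathbb Y$ with steps at most $\mu$ and total length at most $3\ell$.

Divide a geodesic from $x$ to $y$ in $\mathbb X$ into $N$ equal parts. Run walks from all $N+1$ points for time $t$, and glue the couplings of consecutive endpoints. In the limit, the new steps have expected sum at most $\ell$ and expected sum of squares at most $\ell^2/N+8Nt$. Take $N$ large, and then $t$ small. Select an outcome, append $x$ and $y$, and delete consecutive repetitions.

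Let $\tau_l\in[0,1]$ be normalized arclength along this chain. Choose vertices $\zeta_1,\dots,\zeta_j$ of $\Pi$ with maximal absolute determinant. By Cramer's rule, the coordinates of any $v$ in this basis have absolute value at most $\|v\|$. Write
$$(1-\tau_l)\Phi(x)+\tau_l\Phi(y)-\Phi(z_l)=\sum_is_{l,i}\zeta_i .$$
Then $s_{0,i}=s_{I,i}=0$ and $|s_{l+1,i}-s_{l,i}|\le2d(z_l,z_{l+1})$.

We now construct points $z_l=z_l^0,z_l^1,\dots,z_l^j$ in $\mathbb Y$ such that $(z_l^{i-1},z_l^i)$ is a $\zeta_i$-segment of signed length $s_{l,i}$. For $l=0$, all these points equal $x$. To pass from $l$ to $l+1$, apply the claim successively for $i=1,\dots,j$.

The points $w_l=z_l^j$ satisfy $w_0=x$ and $w_I=y$. For some $K_1=K_1(\Delta,p)\ge1$,
$$\begin{aligned}d(w_l,w_{l+1})&\le K_1d(z_l,z_{l+1})\le3K_1\ell\,(\tau_{l+1}-\tau_l),\\\Phi(w_{l+1})-\Phi(w_l)&=(\tau_{l+1}-\tau_l)(\Phi(y)-\Phi(x)).\end{aligned}\tag{9}$$
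For $j=0$, this just means $w_l=z_l$.

*Step 4: the new coordinate.* Put
$$\psi_n=\min(d(x_n,\cdot),2Ar_n),\qquad u_n=(I-\gamma^2r_n^2L)^{-1}\psi_n,$$
where $I$ here is the identity operator. The function $u_n$ is an average of the $P_t\psi_n$, so it is $1$-Lipschitz. Also $Lu_n=(u_n-\psi_n)/(\gamma r_n)^2$. Hence $\Phi_n'=\frac12(\Phi_n,u_n)$ is eventually $R_n$-smooth, with $R_n=\gamma^2r_n/(2A)$.

By (2), we can fix $\gamma=\gamma(A)\le1$ so that $u=\lim u_n/r_n$ satisfies $u(y)-u(x)\ge\ell/2$. Then some step $(w,w')=(w_l,w_{l+1})$ has
$$u(w')-u(w)\ge\ell\,(\tau_{l+1}-\tau_l)/2>0 .$$

Let $(\xi,\beta)\in\mathbb R^j\times\mathbb R$ be a unit vector, and consider $\Phi_\xi+\beta u$.

- If $|\beta|\ge\eta|\xi|/2$, then by (9) its slope across $(w,w')$ has absolute value at least $|\beta|/(12K_1)\ge\eta/(48K_1)$.
- Otherwise, take a vertex $\zeta$ of $\Pi$ with $\xi\cdot\zeta\ge\eta|\xi|$. Along a $\zeta$-segment of length $\mu$ starting at $w$, the slope is at least $\eta|\xi|-|\beta|\ge\eta/4$.

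Only finitely many pairs are involved. Put $\eta'=\eta/(200K_1)$. Then, for ultrafilter-almost all $n$, every unit combination of the coordinates of $\Phi_n'$ has gradient at least $2\eta'$ somewhere within distance $2K_1\mu r_n$ of the vertex representing $w$.

Let $\theta$ be given by Proposition 5.2 for $(\eta',\delta')$. Neither $\theta$ nor $\gamma$ depends on $\mu$. So we may choose $\mu$ with $2K_1\mu r_n\le\theta R_n$. At some time comparable to $r_n^2$, the walk from $w$ is then $(\eta',\delta',\theta R_n)$-good with probability at least $1/2$. By (2), it lies within $O(r_n)$ of $x_n$ with probability at least $3/4$.

By (1), these good vertices have measure at least $c'V(x_n,r_n)$, with $c'>0$ independent of $n$. Since $\delta_n\to0$, this contradicts the choice of the counterexamples. ∎

## 7. The volume of diffusive balls

Let $M_A(r)=\sup\{V(x,r):\alpha(x,r)\le A\}$, with $\sup\emptyset=0$.

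**Proposition 7.1.** For every $A_1$, we have $M_{A_1}(R)\le C(A_1)(R/s)^kM(s)$ for $1\le s\le R$.

*Proof.* We fix constants depending only on $\Delta,p$, in the following order.

1. Put $\eta_0=1$ and $\eta_{j+1}=\eta_j'$, as in Proposition 6.1. Put $H=8/\eta_k$.
2. Let $A_0$ be a sufficiently large multiple of $H$.
3. Put $A=A_0+2+A'(A_0,4,1/4)$, with $A'$ from Lemma 3.2(ii).
4. Take $\delta_{k+1}$ from Lemma 5.1 for $\eta_{k+1}$. For $j=k,\dots,0$, take $\delta_j$ from Proposition 6.1 for $(\eta_j,A,\delta_{j+1})$.

We may assume $A_1\ge2A_0$. From now on, constants may depend on $A_1$. Let $\alpha(o,R)\le A_1$. We may assume that $R$ is large, since the bound is trivial for bounded $R$. Consider this statement, for a constant $b_j\in(0,1]$:

> $(F_j)$ There are $\Phi:\mathcal V\to\mathbb R^j$ and a set $E\subset B(o,R/b_j)$ of $(\eta_j,\delta_j,b_jR)$-good vertices with $m(E)\ge b_jV(o,R)$.

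The statement $(F_0)$ holds with $b_0=1$. Assume $(F_j)$. For $\rho\ge1/\delta_j$, say that $\Phi$ *separates above $\rho$* if
$$d(x,y)\le H|\Phi(x)-\Phi(y)|+r/2\tag{10}$$
whenever $\rho\le r\le b_jR$, $x_0\in E$, $x,y\in B(x_0,Ar)$ and $\alpha(x,r),\alpha(y,r)\le A$.

**Claim.** There is $C_j\ge2$, depending on $b_j$ but not on $\rho$, such that separation above $\rho$ implies
$$V(o,R)\le C_j(R/\sigma)^jM_{A_1}(\sigma)\qquad(C_j\rho\le\sigma\le R/C_j).\tag{11}$$

We may assume that $R/\rho$ is large, since otherwise the range of $\sigma$ is empty.

*A starting scale.* Put $w_a=\exp(-c_0d(\cdot,E)/a)$ and $W(a)=\sum mw_a$. By Lemma 3.2(i),
$$b_jV(o,R)\le W(a)\le C(b_j)V(o,R)\qquad(a\le cR).$$
Hence some $a\in[\rho,C'(b_j)\rho]$ satisfies $W(a)\le2W(a/2)$.

Under the probability measure $mw_a/W(a)$, the function $w_a\le1$ then has mean at least $1/2$. So $w_a\ge1/4$ with probability at least $1/3$. By Lemma 3.1, $\alpha(\cdot,a)>A_0$ with probability at most $1/12$. Therefore
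$$F=\{x:d(x,E)\le A_0a,\ \alpha(x,a)\le A_0\}$$
has $m(F)\ge W(a)/4\ge b_jV(o,R)/4$. The size of $A_0$ needed here does not depend on $b_j$.

*Diffusivity propagates upwards.* Let $x\in F$ and $r=2^ia\le b_jR$, with $i\ge0$. Suppose $\alpha(x,r)\le A_0$, and let $r^2\le t\le4r^2$. Smoothness and the variance bound give $\mathbb E_x|\Phi(X_t)-\Phi(x)|\le(4+2\sqrt k)r$. By the choice of $A$, inequality (10) applies to $(x,X_t)$ with probability at least $3/4$.

So $d(x,X_t)\le C_\Delta Hr$ with probability at least $1/2$. The variance bound gives $D_t(x)\le(C_\Delta H+3)r\le A_0r$. It follows that $\alpha(x,2r)\le A_0$. By induction, $\alpha(x,2^ia)\le A_0$ whenever $2^ia\le2b_jR$. Hence
$$\alpha(x,r)\le2A_0\qquad(x\in F,\ a\le r\le b_jR).$$

*Counting.* Let $x,y\in F$ with $a\le d(x,y)\le b_jR$. Apply (10) with $r=2^ia\le d(x,y)<2r$. This gives
$$|\Phi(x)-\Phi(y)|\ge d(x,y)/(2H).$$
As $\Phi$ is $1$-Lipschitz, Euclidean packing shows the following for $a\le\sigma\le R$: a $\sigma$-separated subset of $F$ has at most $C(R/\sigma)^j$ points in any ball of radius $b_jR/2$.

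By Lemma 3.2(i), each $x\in F$ has $V(x,b_jR/4)\ge c(b_j)V(o,R)$. All these balls lie in a ball about $o$ of volume at most $C(b_j)V(o,R)$. So $F$ is covered by boundedly many balls of radius $b_jR/2$.

A maximal $\sigma$-separated subset of $F$ therefore has at most $C(b_j)(R/\sigma)^j$ points. The $\sigma$-balls about these points cover $F$. For $a\le\sigma\le b_jR$, each has volume at most $M_{A_1}(\sigma)$. This proves (11).

*Increasing $j$.* Suppose $j<k$. Put $\theta_j=1/C_j$ and $\rho=\theta_j^2R$. If $\Phi$ separates above $\rho$, then (11) gives
$$V(o,R)\le\theta_j^{-k}M_{A_1}(\theta_jR).\tag{12}$$
Otherwise Proposition 6.1 applies to some $x,y$ at a scale $r\in[\theta_j^2R,b_jR]$. Lemma 3.2(i) gives $V(x,r)\ge c(b_j)V(o,R)$. So $(F_{j+1})$ holds, with $b_{j+1}$ depending only on $b_j$ and the fixed constants.

If we reach $j=k$, then $\Phi$ separates above $1/\delta_k$. Otherwise Proposition 6.1 would contradict Lemma 5.1. Apply (11) with the admissible $\sigma$ closest to $s$. Since $M(\sigma)\le CM(s)$ and $R/\sigma\le CR/s$, we get
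$$V(o,R)\le C(R/s)^kM(s).\tag{13}$$

*Conclusion.* Each ball under consideration satisfies (13), or (12) for some $j<k$. If $\theta_jR<s$, then (12) implies (13). So $Q(R)=M_{A_1}(R)/R^k$ satisfies
$$Q(R)\le\max\Big(CM(s)/s^k,\ \sup_{s\le R'\le R/2}Q(R')\Big).$$
Induction over dyadic ranges of $R$ completes the proof. ∎

## 8. Arbitrary balls

We need a weak a priori bound. For simple random walk it follows from Zhou's theorem [19]. We include a proof because we allow weights.

**Lemma 8.1.** For each $\varepsilon>0$, we have $\log M(r)\le C_\varepsilon r^\varepsilon$ for $r\ge1$.

*Proof.* Let $h(t)$ be $1$ plus the supremum over $x$ of the Shannon entropy of $p_t(x,\cdot)$. Fix a Markov kernel $\mathcal K$ with $\mathcal K(a,b)\ge\frac12(2\Delta)^{-d(a,b)}$. Comparison with $\mathcal K(x,\cdot)$ shows that $h(t)\le C(1+t)$.

Put $\varphi_t=p_t(x,\cdot)/m$ and $\mathcal H(t)=-\sum m\varphi_t\log\varphi_t$. The logarithmic mean is at most the arithmetic mean, so Cauchy–Schwarz gives
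$$|\dot D_t(x)|\le\sum_{ab}c_{ab}|\varphi_t(a)-\varphi_t(b)|\le\sqrt{\mathcal H'(t)} .$$
Integrating, and adding the variance bound, we get
$$\mathbb E_xd(x,X_t)^2\le Ct\,h(t).\tag{14}$$

Let $T\ge3$ and $\tau>0$, and put $\lambda=(\log T)/\tau$. In the coupling from $(x,y)$, with $\rho=d(x,y)$, add $\lambda Z$ to the rate of the solo clock. Under the new law $\mathbb Q$, the law of $Y$ is unchanged. The drifts of $Z$ and $Z^2$ are at most $-\lambda Z$ and $8-\lambda Z^2$. Hence, on $[0,\tau]$,
$$\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)\le\frac{\lambda^2}p\int_0^\tau\mathbb E_{\mathbb Q}Z_s^2\,ds\le\frac\lambda p(\rho^2+8\tau),\qquad\mathbb E_{\mathbb Q}Z_\tau\le\rho/T .$$
Compare the $\mathbb Q$-law of $(X_\tau,Y_\tau)$ with the law $p_\tau(x,a)\mathcal K(a,b)$. The chain rule and data processing give
$$\mathrm{KL}\big(p_\tau(y,\cdot)\,\|\,p_\tau(x,\cdot)\mathcal K\big)\le C(\log T)(1+\rho^2/\tau)+C\rho/T.\tag{15}$$

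Write $T=Ns$, with $N\le2T$ an integer. The entropy of $X_T$ is the sum, over $0\le i<N$, of the conditional mutual informations $I(X_T;X_{(i+1)s}\mid X_{is})$. The last term is at most $h(s)$. Each other term is at most the expectation of (15), with $x=X_{is}$, $y=X_{(i+1)s}$ and $\tau=(N-i-1)s$. Using (14),
$$h(T)\le C(\log T)^2\big(h(T/N)+N\big).$$
Take $N=\lceil T^\varepsilon\rceil$, with $\varepsilon<1/2$. Induction gives $h(T)\le C_\varepsilon T^{2\varepsilon}$ for $T\ge1$.

Finally, the set $\{z:p_T(x,z)\ge e^{-2h(T)}\}$ has at most $e^{2h(T)}$ elements and probability at least $1/2$. By (1), $V(x,\sqrt T)\le Ce^{2h(T)}$. ∎

**Proof of Theorem 1.** Put
$$W_o(R)=\sum_xm(x)e^{-c_0d(o,x)/R}.$$
Lemma 8.1 gives $\log W_o(R)\le C_\varepsilon R^\varepsilon$ for every $\varepsilon>0$.

Let $\lambda$ be the mean of $d(o,\cdot)/R$ under the associated probability measure. By Jensen's inequality, $\lambda\le C\log(W_o(2R)/W_o(R))$. By Lemma 3.1 and Markov's inequality, some $x$ satisfies
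$$d(o,x)\le3\lambda R,\qquad\alpha(x,R)\le A_1,$$
where $A_1=A_1(\Delta,p)$. By Lemma 3.2(i), there is a constant $K\ge2$ with $W_x(R/K)\le CV(x,R)$. Therefore
$$W_o(R/K)\le e^{3c_0K\lambda}W_x(R/K)\le CM_{A_1}(R)\Big(\frac{W_o(KR)}{W_o(R/K)}\Big)^{C}.$$

Now fix $1\le r\le R$. Put $z_i=\log W_o(K^{2i}R)$ and $B=\log\big((R/r)^kM(r)\big)$. Apply the last inequality at scale $K^{2i+1}R$, and use Proposition 7.1. For some $\gamma=\gamma(\Delta,p)\in(0,1)$, this gives
$$z_i\le(1-\gamma)\big(B+C(i+1)\big)+\gamma z_{i+1}.$$
The a priori bound, with $\varepsilon$ small, gives $\gamma^iz_i\to0$. Iterating, we obtain $z_0\le B+C$. Since $V(o,R)\le eW_o(R)$ and $o$ is arbitrary, the theorem follows. ∎

**Proof of Corollary 2.** Part 1 and the diameter bound are immediate. If $\Delta\le5$, growth is at most quadratic, and the Nash-Williams criterion gives recurrence.

For the spectral gap, we may assume that $n$ is large. Let $R$ be the least power of $2$ with $M(R)\ge m(\mathcal V)/2$. Theorem 1 gives $R\ge cn^{1/k}\ge4$, and also a vertex $x$ with $V(x,R/4)\ge c\,m(\mathcal V)$. On the other hand, $V(x,R/2)<m(\mathcal V)/2$. So the $1$-Lipschitz function $d(x,\cdot)$ has stationary variance at least $cR^2$, and the gap is at most $C/R^2$. ∎

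## 9. Proof of Theorem 3

We build a slowly widening strip whose horizontal coordinate performs a biased walk.

**The graph.** Put
$$\phi(s)=\exp(-2^{5-s}),\qquad S(b)=\sum_{i\ge0}\phi(b-i).$$
The function $S$ is continuous and increasing. It satisfies $S(b)\asymp b$ for $b\ge2$, and $\phi(s)\le S(s)\le2\phi(s)$ for $s\le1$.

Define $(F_u)_{u\ge0}$ by $F_0=S(2)$, letting $\log F_u$ have slope $\lambda_i$ on consecutive intervals of length $L_i=\lceil i/\lambda_i\rceil$. Here $1>\lambda_1>\lambda_2>\dots>0$. Put $b_u=S^{-1}(F_u)$.

On the $i$-th interval, $b_u$ stays in a compact set that does not depend on the slopes. So, by choosing the slopes small, we can make $b_{u+1}-b_u$ as small as we like there. In particular, we keep it below $1/10$. Below, $\approx$ denotes an equality whose error can be made arbitrarily small on each interval in this way.

The vertices of $G$ are the pairs $(u,v)\in\mathbb Z_{\ge0}^2$ with $u+v$ even and $v\le b_u+1$. Two vertices are adjacent if they differ by $(\pm1,\pm1)$. This is a connected induced subgraph of a rotated square lattice.

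**The conductances.** For $u\ge0$ and $u+v$ odd, put
$$\Psi(u,v)=\begin{cases}F_u^{-1}\sum_{0\le i<v}\phi(b_u-i),&v\le b_u,\\1,&v>b_u.\end{cases}$$
To the lattice edge joining $(u,v)$ and $(u',v+1)$, where $u,u'\ge0$ and $|u-u'|=1$, assign
$$\mathcal J=\Psi(u,v+1)-\Psi(u',v).$$
This vanishes unless $0\le v\le b_{u'}$, which is the condition for the edge to lie in $G$. On edges of $G$,
$$F_u\mathcal J\approx\begin{cases}\phi(b_u-v),&v+1\le b_u,\\S(b_u-v),&v+1>b_u.\end{cases}\tag{16}$$
Give the edge conductance $F_{\min(u,u')}\mathcal J$. By (16), the conductances are bounded above and below. Let $q(x,\cdot)$ be the probability measure proportional to the conductances at $x$.

**Curvature.** At $(u,v)$, the two values of $\mathcal J$ towards either adjacent column add up to the same number, $\Psi(u,v+1)-\Psi(u,v-1)$. So a step goes right with probability
$$\frac{F_u}{F_u+F_{u-1}},\qquad F_{-1}:=0 .$$
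By log-concavity, this is non-increasing in $u$.

Condition on either horizontal direction, and consider the logarithm of the odds of going up rather than down. It is $+\infty$ when $v=0$, and $-\infty$ when the upward edge is absent. Otherwise, by (16), it is
$$\approx-2^{4-b_u+v}+\vartheta,$$
where $0\le\vartheta\le\log2$, and $\vartheta=0$ unless $v>b_u-1$.

Compare adjacent vertices in rows $v$ and $v+1$. The main term drops by $\approx2^{4-b_u+v}$. This drop is bounded below on each interval, and it exceeds $3$ if $\vartheta\ne0$ at the upper vertex. If the lower vertex lacks an upward edge towards an adjacent column, the upper vertex has no upward edges. So, for small enough slopes, the upper vertex is no more likely to step up than the lower one, whichever horizontal directions the two take.

Couple the horizontal steps monotonically, and then the vertical steps monotonically. Two adjacent walkers then remain adjacent. Hence the curvature is non-negative.

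**Failure of doubling and diffusivity.** Let $o=(0,0)$. For large integers $r$, we have $B(o,r)=\{u\le r\}$, so $V(o,r)\asymp\sum_{u\le r}F_u$. At the end $r_i\ge L_i$ of the $i$-th interval,
$$\frac{V(o,r_i)}{V(o,r_i/2)}\ge c\,\frac{F_{\lceil3r_i/4\rceil}}{F_{\lfloor r_i/2\rfloor}}\ge ce^{i/4}.$$

The horizontal coordinate of the walk is a submartingale. Its drift is at least $\tanh(\lambda_i/2)\ge\lambda_i/3$ until it reaches $L_i$. So it reaches $L_i$ by time $t=6L_i/\lambda_i$ with probability at least $1/2$. Thus $D_t(o)\ge L_i/2$, and $D_t(o)^2/t\ge i/24$. ∎
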